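\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\gh}{\widehat{\mathfrak g}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\Wt}{\widetilde W}
\newcommand{\vl}{\vec\lambda}
\newcommand{\Gr}{\mathrm{Gr}}
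\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\title[Theta functions of fractional level]{A Hitchin connection on nonabelian
theta functions of fractional level for parabolic $G$-bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a simple, simply connected complex group. We extend the Hitchin
connection for parabolic $G$-bundles to every nonnegative rational power of the
determinant of cohomology, whether or not that power is a line bundle. The theta
functions form a projective local system of finite rank on the locus of very
stable bundles. We prove a Verlinde formula for the rank in every genus. Its
fusion ring is built from an ordinary fusion ring and the
Chern--Schwartz--MacPherson classes of the Schubert cells of the affine
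Grassmannian.
\end{abstract}
\maketitle

\section{Introduction}

This paper removes the integrality hypothesis from the construction of the
Hitchin connection for parabolic $G$-bundles, and computes the rank of the local
systems that result. Throughout, $G$ is a simple, simply connected complex group
with Lie algebra $\g$ and dual Coxeter number $h^\vee$. We begin with some
background.

\paragraph{\bf The Hitchin connection}
Hitchin \cite{Hi} showed that the spaces of nonabelian theta functions of a
varying curve carry a flat projective connection. Laszlo \cite{La} identified it
with the connection of Tsuchiya--Ueno--Yamada \cite{TUY} on conformal blocks.
Biswas--Mukhopadhyay--Wentworth \cite{BMW1} treated the relative moduli space
$\pi:M^{par,rs}_G\to S$ of regularly stable parabolic bundles, with its
determinant of cohomology $\cL_\phi$. Under a lower bound on the orbifold genus,
they construct a flat projective connection on $\pi_*\cL_\phi^{a}$ for those
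$a\in\Q$ \emph{such that $\cL_\phi^{a}$ is a line bundle}. The comparison with
conformal blocks is in \cite{BMW2}. Later work deals with other determinants
\cite{Ou}, twisted and parahoric groups \cite{BBMP,BP}, and genus zero \cite{AH}.
In all these results the level is an integer.

\paragraph{\bf Fractional level}
Representation theory suggests that integrality is not needed. Kac and Wakimoto
\cite{KW} found modular invariant modules at the \emph{admissible} levels. These
are the numbers $k=-h^\vee+p/q$, with $p,q$ coprime positive integers, such that
$p\ge h^\vee$ if $q$ is prime to the lacing number $r^\vee$, and $p$ is at least
the Coxeter number otherwise. Every rational $k\ge0$ is admissible.

\medskip
{\bf Question}. \emph{Do theta functions, the Hitchin connection and the Verlinde
formula survive when $\cL_\phi^{a}$ is not a line bundle?}
\medskip

Let $\pi:\cP\to S$ be the stack of quasi-parabolic $G$-bundles on a family of
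$n$-pointed curves. A rational level $k$ and rational weights
$\vl=(\lambda_1,\dots,\lambda_n)$ define a rational power $\cL_{k,\vl}$ of a line
bundle. Up to pull-backs from $S$, every $\cL_\phi^a$ has this form. Such a power
exists locally and is unique up to roots of unity, so its local holomorphic
sections make sense. We call a local section a \emph{theta function} if it is
killed by the null fields of the affine vertex algebra of level $k$
(Definition \ref{def:theta}). This is a linear system of differential equations
along the fibers of $\pi$. We write $\Theta_{k,\vl}$ for its sheaf of solutions.

To describe the rank we need three objects.
\begin{itemize}
\item $\cF_k$ is the free abelian group on the finite set $A_k$ of admissible
weights. The extended affine Weyl group $\Wt$ acts on it by signed permutations;
see \eqref{eq:action}.
\item $\cF_k^\circ\subset\cF_k$ is spanned by the integral weights. The finite
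Weyl group $W$ fixes it pointwise.
\item $H_*(\Gr)$ is the integral homology of the affine Grassmannian of the
adjoint group, with the Pontryagin product. The Chern--Schwartz--MacPherson
classes $c_w$ of the Schubert cells $X_w$, $w\in\Wt/W$, form a basis.
\end{itemize}
For a weight $\mu$ put $\mu^*=-w_0\mu$, where $w_0\in W$ is the longest element.

\medskip
{\bf Main Theorem}. \emph{Let $\mathcal C\to S$ be a family of smooth $n$-pointed
projective curves of any genus $g$, with $S$ smooth. Let $k$ be admissible, for
instance any rational number $k\ge0$, and let $\vl$ be rational weights.}
\begin{enumerate}
\item \emph{On the very stable locus, which is open and dense in each fiber of
$\pi$, the sheaf $\Theta_{k,\vl}$ is locally free of finite rank over
$\pi^{-1}\cO_S$. It has a flat projective connection given by a heat operator.}
\item \emph{If $\cL_{k,\vl}$ is a line bundle, then
$\Theta_{k,\vl}=\pi^{-1}\pi_*\cL_{k,\vl}$ with the Hitchin connection.}
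\item \emph{The rank $r_g(\vl)$ is zero unless all $\lambda_i$ lie in $A_k$. The
three point ranks in genus zero make $\cF_k$ a reduced commutative ring, and}
\[
r_g(\vl)=\sum_{\xi:\,\cF_k\to\C}\xi(\Omega)^{g-1}\prod_{i=1}^n\xi([\lambda_i]),
\qquad \Omega=\sum_{\mu\in A_k}[\mu][\mu^*],
\]
\emph{where $\xi$ runs over the ring homomorphisms.}
\item \emph{$\cF_k^\circ$ is a subring, and the map}
\[
\cF_k^\circ\otimes H_*(\Gr)\longrightarrow\cF_k,\qquad a\otimes c_w\longmapsto wa,
\]
\emph{is a surjective ring homomorphism.}
\end{enumerate}
\medskip

Parts (1) and (2) contain the Main Theorem of \cite{BMW1}. Indeed, under its genus
hypothesis, sections over $M_G^{par,rs}$ extend to the stack, and there are none
for $a<0$. Part (4) expresses all structure constants through those of
$\cF_k^\circ$. The latter are given by the Kac--Walton formula, except possibly
for $F_4$, and for $G_2$ with $3\mid q$ (Proposition \ref{prop:KW}). In those two
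cases the Main Theorem holds as stated, but we do not evaluate the constants of
$\cF_k^\circ$.

\paragraph{\bf Key difference at fractional level}
Theta functions are now multivalued, and may be singular off the very stable
locus. So there is no direct image to which vanishing theorems and Riemann--Roch
could be applied. Nor is the rank that of the coinvariants at the trivial bundle,
which is not very stable in positive genus.

\paragraph{\bf Main ideas}
Part (1) is a short deduction from the heat operators of Ben-Zvi--Frenkel
\cite{BZF} and a theorem of Arakawa \cite{A1}. It does not show that any theta
function exists. That comes from (3) and (4), which rest on the following steps.
\begin{itemize}
\item We degenerate the bundle together with the curve, to an orbifold node where
the structure group reduces to a torus. Only highest weight modules appear at
this node, and these are completely reducible \cite{A2}.
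\item A nonintegral simple reflection of a weight acts on the equations for theta
functions by a Beilinson--Bernstein intertwining functor. Ranks in genus zero
thereby become Euler characteristics of spaces of Hecke modifications.
\item Very stability supplies the transversality that allows these Euler
characteristics to be computed in $H_*(\Gr)$.
\end{itemize}

For most denominators the formula factors. Let $\Lambda$ be the weight lattice and
$Q^\vee\subset\Lambda$ the coroot lattice.

\begin{corollary}\label{cor:product}
Suppose that $q$ is prime to $[\Lambda:Q^\vee]$ and that the $\lambda_i\in A_k$ are
integral. Then $r_g(\vl)=r_g^\circ(\vl)\,N_g(q)$. Here $r_g^\circ$ is given by the
formula in {\rm(3)} for the ring $\cF_k^\circ$, and the integer
$N_g(q)\ge q^{g\rk G}$ depends only on $G$, $g$ and $q$. For $G\ne F_4$, the factor
$r^\circ_g(\vl)$ is the classical Verlinde number of level $p-h^\vee$.
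\end{corollary}

For example, the square root of the theta bundle $\cL$ on the moduli of
$\mathsf{SL}_3$-bundles has exactly
$(12^{g-1}+4^{g-1}+2\cdot3^{g-1})\,h^0(\cL^4)$ independent theta functions near
any very stable bundle (Example \ref{ex:sl3}).

\paragraph{\bf Earlier work at fractional level}
The closest is that of Feigin--Malikov \cite{FM}. For $\mathsf{SL}_2$ they
introduced the $\cD$-module of coinvariants on parabolic bundles and studied its
finiteness and fusion rules; the rules were found by Awata--Yamada \cite{AY}.
Furlan--Ganchev--Petkova \cite{FGP} proposed fusion rings for $\mathfrak{sl}_3$,
organized by the affine Weyl group. In genus one, Arakawa--van Ekeren--Li
\cite{AvEL} show that admissible characters span the conformal blocks. Creutzig
\cite{Cr} computed $\cF_k^\circ$ for simply laced $G$. To our knowledge, (3) and (4)
are new for general $G$.

\paragraph{\bf Organization}
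Section \ref{sec:prelim} states the results that we quote. Section
\ref{sec:theta} constructs the connection, Section \ref{sec:sew} proves
factorization, and Section \ref{sec:hecke} computes the fusion ring. The proofs
are assembled in Section \ref{sec:proof}. The appendix treats $\cF_k^\circ$.
Theta functions are holomorphic; all $\cD$-modules are algebraic.

\section{Admissible modules and heat operators}\label{sec:prelim}

\subsection{Admissible weights}
Fix a Borel subalgebra $\mathfrak b=\h\oplus\mathfrak n$. The invariant form for
which long roots have square length $2$ embeds the coweight lattice $\Lambda^\vee$
in $\Lambda$, and defines the central extension $\gh$ of $\g((z))$. All
$\gh$-modules are smooth of level $k$. We write $M(\lambda)$ and $L(\lambda)$ for
the Verma and simple modules of highest weight $\lambda\in\h^*$. Let
$I\subset G[[z]]$ be the Iwahori subgroup, and put
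$\widehat{\mathfrak n}=\mathfrak n+z\g[[z]]$.

The group $\Wt=\Lambda^\vee\rtimes W$ acts on $\h^*$ by
\[
(t_\nu w)\cdot\lambda=w(\lambda+\rho)-\rho+\tfrac pq\,\nu .
\]
It is generated by the simple affine reflections $s_j$ and the elements of length
zero. Put $\epsilon(w)=(-1)^{\ell(w)}$. For a real affine root $\beta$, let
$\langle\lambda+\rho,\beta^\vee\rangle$ be the pairing at level $p/q$. The roots
for which it is an integer form a root system $\Delta(\lambda)$, with Weyl group
$W(\lambda)$.

By definition, $\lambda\in A_k$ if $\Delta(\lambda)$ is $\Wt$-conjugate to
$\Delta(0)$ and $\langle\lambda+\rho,\beta^\vee\rangle>0$ for all positive
$\beta\in\Delta(\lambda)$. This finite set contains $0$ and is stable under $*$.
Its integral elements are dominant; they form the subset $A_k^\circ$. We have
$A_k\subset\Wt\cdot A_k^\circ$.

For $\eta\in\Wt\cdot A_k$ there is a unique $u\in W(\eta)$ with
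$u\cdot\eta\in A_k$. Put $[\eta]=\epsilon(u)[u\cdot\eta]\in\cF_k$. Then
$w[\eta]=\epsilon(w)[w\cdot\eta]$ is an action of $\Wt$ on $\cF_k$. For
$\lambda\in A_k$ and $\ell(\omega)=0$ it reads
\begin{equation}\label{eq:action}
\omega[\lambda]=[\omega\cdot\lambda],\qquad
s_j[\lambda]=\begin{cases}[\lambda]&\text{if }\alpha_j\in\Delta(\lambda),\\
-[s_j\cdot\lambda]&\text{if }\alpha_j\notin\Delta(\lambda),\end{cases}
\end{equation}
and the weights on the right lie in $A_k$.

Let $V_k$ be the vacuum vertex algebra, $J$ its maximal ideal, and $L_k=V_k/J$. For
a $\gh$-module $M$, let $\overline M$ be its quotient by the images of the modes
$a_{(m)}$, $a\in J$. This is the largest quotient that is an $L_k$-module. Its
formation commutes with conjugation by the loop group.

\begin{theorem}[{\sc Arakawa, Arakawa--van Ekeren}]\label{thm:ara}
Let $k$ be admissible.
\begin{enumerate}
\item The ideal of $\Sym\g=V_k/z^{-2}\g[z^{-1}]V_k$ defined by $J$ has its zero set
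in the nilpotent cone. For integral $k$ the zero set is $\{0\}$ \cite{A1}.
\item $L(\lambda)$ is an $L_k$-module if and only if $\lambda\in A_k$, and
$L_k$-modules in category $\cO$ are completely reducible \cite{A2}.
\item The Zhu algebra of $L_k$ is a finite product of primitive quotients of
$U(\g)$, given by the simple $\g$-modules with highest weights in $A_k$
\cite[Sec.\ 3]{AvE}.
\end{enumerate}
\end{theorem}

In particular $\overline{M(\lambda)}$ is $L(\lambda)$ for $\lambda\in A_k$, and is
zero otherwise.

\begin{corollary}\label{cor:sing}
Let $v$ be a vector of an $L_k$-module with $\widehat{\mathfrak n}v=0$. Then
$v=\sum_{\mu\in A_k}v_\mu$, where $v_\mu\in U(\h)v$ is zero or is the highest
vector of a copy of $L(\mu)$.
\end{corollary}

\begin{proof}
By (3), the center of $U(\g)$ acts on $U(\h)v$ through a reduced finite quotient
supported at regular infinitesimal characters. The Harish-Chandra map
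$\h^*\to\h^*/W$ is finite, and \'etale over these points. So $U(\h)v$ is a finite
dimensional semisimple $\h$-module, and (2) applies.
\end{proof}

\subsection{Heat operators}
Let $\vec p=(p_1,\dots,p_n)$ be the marked points and $P_1,\dots,P_n$ the standard
parabolic subgroups defining $\cP$. We may assume $n\ge1$, by adding a point with
$P_i=G$ and weight $0$. For rational characters $\lambda_i$ of $P_i$, put
\[
\cL^k=\operatorname{Det}(\ad)^{k/2h^\vee},\qquad
\cL_{k,\vl}=\cL^k\otimes\cL_{\lambda_1}\otimes\dots\otimes\cL_{\lambda_n},
\]
where $\cL_{\lambda_i}$ is the Borel--Weil bundle of the flag at $p_i$.

Locally on $S$, choose coordinates $z_i$ at the $p_i$. Let $\widehat\cP\to\cP$
parametrize bundles trivialized on the formal discs. The $n$ copies of $\gh$ act
at level $k$ on the local sections of $\cL^k$ over $\widehat\cP$. Sections of
$\cL_{k,\vl}$ are those on which each
$\widehat{\mathfrak p}_i=\mathfrak p_i+z_i\g[[z_i]]$ acts by $\lambda_i$.

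Lift a vector field $\theta$ on $S$ to $\mathcal C\setminus\vec p$, with expansions
$\theta+\xi_i\partial_{z_i}$. The lift defines a first order operator
$\widehat\theta$ on $\cL^k$. Let $T_i(\xi)$ be the Sugawara operator at $p_i$,
normalized by $[T_i(\xi),X]=\xi\,\partial_{z_i}X$.

\begin{theorem}[{\sc Ben-Zvi--Frenkel} \cite{BZF}]\label{thm:heat}
For $k\ne-h^\vee$, the operator $D_\theta=\widehat\theta-\sum_iT_i(\xi_i)$ commutes
with each copy of $\gh$. Modulo $\cO_S$ it depends only on $\theta$, is
$\cO_S$-linear in $\theta$, and preserves brackets. It thus defines a flat
projective heat operator on $\cL_{k,\vl}$.
\end{theorem}

\section{Towards theta functions of fractional level}\label{sec:theta}

\subsection{Theta functions and coinvariants}

\begin{definition}\label{def:theta}
A local holomorphic section $s$ of $\cL_{k,\vl}$ is a \emph{theta function} if
$a_{(m)}s=0$ at each marked point, for all $a\in J$ and $m\in\Z$.
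\end{definition}

Put $H=\bigotimes_i\overline{M(\lambda_i)}$. A theta function is the same as a
homomorphism from $H$ to the sheaf of sections of $\cL^k$ on $\widehat\cP$. So
there are none unless all $\lambda_i\in A_k$, which we assume from now on.

Let $\cV=\cV_{\vl}$ be the localization of $H$ on $\cP$ (see \cite[Sec.\ 2]{BZF} and
\cite[Ch.\ 17--18]{FBZ}). It is a cyclic module over the sheaf of relative
differential operators on $\cL_{k,\vl}$, and $\Theta_{k,\vl}$ is its sheaf of
solutions. Its fiber at a parabolic bundle $E$ on a curve $C$ is
\[
\cV_E=H/\g_EH,\qquad \g_E=H^0(C\setminus\vec p,\ad E).
\]
Here we use trivializations at the $p_i$ adapted to the flags. The central
extension splits over $\g_E$, and the splitting is unique because $\g_E$ is perfect.

\subsection{Very stable bundles}
A \emph{Higgs field} on $E$ is a section of $\ad E\otimes K_C(\sum p_i)$ whose
residues lie in the nilradicals of the flags. We call $E$ \emph{very stable} if it
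has no nonzero nilpotent Higgs field \cite{Lau}. The next argument is that of
\cite{Gi}.

\begin{lemma}\label{lem:vs}
On every pointed curve there are very stable parabolic bundles.
\end{lemma}

\begin{proof}
A nilpotent Higgs field $\varphi\neq0$ takes values in the nilradical of some Borel
reduction of $E$. Parabolic bundles with a Borel reduction of given degree, in
given relative positions to the flags, form a smooth stack. Its tangent space is
$H^1$ of a subsheaf of the bundle of Borel subalgebras, so it is annihilated by the
covector $\varphi$. Hence $E$ is a critical value of one of countably many maps of
smooth stacks. By generic smoothness these critical values do not cover $\cP$.
\end{proof}

We state finiteness in a form that also applies to nodal curves. Let $B$ be a
noetherian $\C$-algebra. Let $\mathfrak a\subset\bigoplus_i\g\otimes B((z_i))$ be a
$B$-Lie subalgebra, lifted to the central extension, such that
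\[
T=\bigoplus_i\g\otimes B((z_i))\Big/\Big(\mathfrak a+
\bigoplus_i\widehat{\mathfrak p}_i\,\widehat\otimes\,B\Big)
\]
is a finite $B$-module. By the residue pairing, a linear form on a geometric fiber
of $T$ is a tuple $(\varphi_i)$ of $\g$-valued Laurent differentials.

\begin{lemma}\label{lem:finite}
Suppose that over a point of $\operatorname{Spec}B$ the only such linear form with
all $\varphi_i$ nilpotent is zero. Then the same holds on a neighborhood, and there
$(B\otimes H)/\mathfrak a(B\otimes H)$ is a finite $B$-module.
\end{lemma}

\begin{proof}
Let $F$ run over homogeneous generators of the invariant polynomials on $\g$. By
Theorem \ref{thm:ara}(1), some power $F^N$ is the image of a vector $a\in J$ of
conformal weight $d=N\deg F$. The Poincar\'e--Birkhoff--Witt monomials of $a$ that
involve $z^{-2}\g[z^{-1}]$ have fewer than $d$ factors. Therefore the modes of $a$,
applied to the highest vector at $p_i$, give relations in $H$ whose symbols are the
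Laurent coefficients of $F(\varphi_i)^N$.

Let $R$ be the quotient of $\Sym_BT$ by all these coefficients. The associated
graded module of the coinvariants is a quotient of $R$, and the geometric points of
$R$ are the nilpotent tuples. By hypothesis, the given fiber of $R$ vanishes in some
degree. By Nakayama's lemma, on a neighborhood $R$ vanishes in that degree, and so
in all higher degrees.
\end{proof}

\subsection{The connection}

\begin{proposition}\label{prop:conn}
Parts {\rm(1)} and {\rm(2)} of the Main Theorem hold. The rank $r_g(\vl)$ equals
$\dim\cV_E$ for every very stable $E$ on every smooth curve of genus $g$.
\end{proposition}

\begin{proof}
For $\mathfrak a=\g_E$, Serre duality identifies linear forms on $T$ with Higgs
fields. By Lemmas \ref{lem:vs} and \ref{lem:finite}, the very stable locus is open
and fiberwise dense, and $\cV$ is $\cO$-coherent on it. The operators $D_\theta$
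commute with $\gh$. They therefore preserve theta functions, and they make $\cV$ a
module over twisted differential operators on the total space $\cP$. A coherent
sheaf with such an action is locally free. The Frobenius theorem along the fibers
now gives (1). The rank is independent of the curve because the moduli of pointed
curves is connected.

For integral $k$, the proof of Lemma \ref{lem:finite} works with linear functions
$F$. So $\cV$ is locally free on all of $\cP$, and its fiber at the trivial bundle
is the space of covacua. Global sections of $\cL_{k,\vl}$ generate integrable
modules, hence are theta functions. By \cite{LS} they form a space of the same
dimension as the covacua, so they give all theta functions. On them $D_\theta$ is
the connection of \cite{TUY}. By \cite{BMW2} this is the connection of \cite{BMW1}
whenever the latter is defined.
\end{proof}

Refining the flags does not change $\cV_E$. From now on all flags are complete.

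\subsection{Adding points}
Let $C$ be a smooth curve, possibly disconnected, such that $\vec p$ meets every
component. Mark some further points $\vec x$. We use two standard facts.

\begin{lemma}\label{lem:add}
\begin{enumerate}
\item Let $\mathfrak q$ be an open subalgebra of $\bigoplus_{\vec x}\g[[z]]$. The
coinvariants of $H\otimes\Ind_{\mathfrak q}\C$ equal the coinvariants of $H$ under
the sections of $\ad E$ on $C\setminus\vec p$ whose expansions at $\vec x$ lie in
$\mathfrak q$.
\item For a smooth module $M$ at the points $\vec x$, the modules $H\otimes M$ and
$H\otimes\overline M$ have the same coinvariants.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $C\setminus\vec p$ is affine, $\mathfrak q$ and the sections on
$C\setminus(\vec p\cup\vec x)$ together span $\bigoplus_{\vec x}\g((z))$. So (1)
follows from the Poincar\'e--Birkhoff--Witt theorem, as in \cite[Sec.\ 2]{Be}.

For (2), choose a rational coordinate and a rational trivialization of $E$, both
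regular at the marked points. By (1), an invariant functional $\psi$ on $H\otimes M$
extends uniquely to $\psi_y$ on $H\otimes M\otimes V_k$, with $V_k$ placed at a
variable point $y$. The function $y\mapsto\psi_y(m\otimes a)$ is rational. Its
Laurent expansion at any marked point is $\sum_j\psi(a_{(j)}m)z^{-j-1}$, with the
modes acting at that point \cite[Ch.\ 9--10]{FBZ}. For $a\in J$ the expansions at
$\vec p$ vanish. Hence so do those at $\vec x$.
\end{proof}

\section{Sewing along an orbifold node}\label{sec:sew}

\begin{theorem}[{\sc Factorization}]\label{thm:fact}
For weights in $A_k$ we have $r_g(\vl,0)=r_g(\vl)$,
$r_0(\lambda,\mu^*)=\delta_{\lambda\mu}$, and
\[
r_{g+1}(\vl)=\sum_{\mu\in A_k}r_g(\vl,\mu,\mu^*),\qquad
r_{g+g'}(\vl,\vl')=\sum_{\mu\in A_k}r_g(\vl,\mu)\,r_{g'}(\vl',\mu^*).
\]
\end{theorem}

The proof adapts the sewing of \cite{TUY}. Orbifold nodes were used for integrable
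modules in \cite{HK}.

\begin{proof}
The first identity is Lemma \ref{lem:add} with $M=V_k$. For the second, the general
parabolic bundle on $(\PP^1,0,\infty)$ is trivial with opposite flags. An invariant
functional is then a $\g[z^{\pm1}]$-invariant pairing between a simple highest
weight module and a simple lowest weight module. It is determined by its value on
the two generators, and it exists exactly when their weights are opposite. In
particular the graded dual $L(\mu)^\vee$, placed at $\infty$, is $L(\mu^*)$ for the
opposite flag.

We treat the last two identities together. Let $\widetilde C$ be a smooth curve
with one or two components, each meeting $\vec p$. Let $x,y$ be two further points
whose identification makes it connected. Choose a very stable parabolic bundle
$\widetilde E$ with flags at $\vec p,x,y$. Choose coordinates $z,z'$ at $x,y$, and
trivializations there in which the flags are $\mathfrak b$ and its opposite
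$\mathfrak b^-$.

\emph{Step 1: the family.} Let $m$ be twice the Coxeter number, let
$\gamma=2\rho^\vee$, and put $B=\C[[t]]$. Let $\zeta\in\mu_m$ act on $\C[[u,v]]$ by
$(\zeta u,\zeta^{-1}v)$, and on the trivial $G$-bundle by $\gamma(\zeta)$. Put
$t=uv$. Modulo each power of $t$, glue the quotient stack to the trivial deformation
of $\widetilde C\setminus\{x,y\}$ by $z=u^m$, $z'=v^m$. Glue the bundle to
$\widetilde E$ by $u^\gamma$ and $v^{-\gamma}$. By Grothendieck's existence theorem
we obtain a proper orbifold curve over $B$ with a parabolic $G$-bundle $E$. The
generic fiber is an ordinary smooth connected curve.

For $X$ of weight $\alpha$ (a root or zero), give $Xz^j$ the degree
$\alpha(\gamma)+jm$. Each simple affine root has degree $2$. Near the node, the
sections of $\ad E$ are topologically spanned by the invariant monomials $Xu^av^b$.
Their expansions at $x$ and $y$ are the pairs
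\begin{equation}\label{eq:pairs}
\big(t^bXz^j,\ t^aXz'^{-j}\big),\qquad a,b\ge0,\quad a-b=\deg(Xz^j).
\end{equation}
Let $\mathfrak a$ be the Lie algebra of sections of $\ad E$ away from $\vec p$. The
cocycles at $x$ and $y$ cancel on the pairs \eqref{eq:pairs}. So the splitting for
$\widetilde C\setminus\{\vec p,x,y\}$ induces a lift of $\mathfrak a$ to the central
extension at $\vec p$. By uniqueness it is the usual lift on the generic fiber. Put
$\cV=(B\otimes H)/\mathfrak a(B\otimes H)$.

\emph{Step 2: finiteness.} By \eqref{eq:pairs}, $\mathfrak a/t\mathfrak a$ consists
of the sections of $\ad\widetilde E$ on $\widetilde C\setminus\vec p$ whose values at
$x$ and $y$ lie in $\mathfrak b$ and $\mathfrak b^-$ and have the same
$\h$-component. Call this local condition $\mathfrak q$. A linear form on $T/tT$ is
then a section of $\ad\widetilde E\otimes K(\sum p_i+x+y)$, with residues in the
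nilradicals at $\vec p$ and in the Borel subalgebras at $x,y$. If it is nilpotent
near $\vec p$, it is nilpotent everywhere, and so are its residues. It is then a
nilpotent Higgs field on $\widetilde E$, hence zero. By Lemma \ref{lem:finite}, $\cV$
is finite over $B$ and the generic fiber of $E$ is very stable. So the generic rank
of $\cV$ is the left side of the identity.

\emph{Step 3: the special fiber.} By Lemma \ref{lem:add}, $\cV/t\cV$ is the space of
coinvariants on $\widetilde C$ of $H\otimes\overline{\Ind_{\mathfrak q}\C}$. The
generator of $\Ind_{\mathfrak q}\C$ is killed by the two pro-nilpotent radicals and
by the diagonal $\h$. Corollary \ref{cor:sing} therefore gives
\[
\overline{\Ind_{\mathfrak q}\C}=\bigoplus_{\mu\in A_k}L(\mu)\otimes L(\mu)^\vee,
\]
with generator $\sum_\mu v_\mu\otimes v_\mu^\vee$. So $\dim\cV/t\cV$ is the right
side of the identity. Moreover, $(\cV/t\cV)^*$ is spanned by the functionals
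$h\mapsto\psi(h\otimes v_\mu\otimes v_\mu^\vee)$, where $\psi$ is an invariant
functional on $H\otimes L(\mu)\otimes L(\mu)^\vee$.

\emph{Step 4: sewing.} Write $L(\mu)=\bigoplus_{d\ge0}L(\mu)_d$, where
$L(\mu)_0=\C v_\mu$ and an element of degree $e$ lowers $d$ by $e$. The pieces are
finite dimensional. Let $\mathbf 1_d\in L(\mu)_d\otimes L(\mu)_d^*$ be the identity.
The series $\sum_dt^d\mathbf 1_d$ is killed by every pair \eqref{eq:pairs}, because
$b+\deg(Xz^j)=a$. Hence
\[
h\longmapsto\sum_{d\ge0}t^d\,\psi(h\otimes\mathbf 1_d)
\]
defines a $B$-linear map $\cV\to B$. Thus every functional on $\cV/t\cV$ lifts, and
the finite $B$-module $\cV$ is free.
\end{proof}

Define $[\lambda][\mu]=\sum_\nu r_0(\lambda,\mu,\nu^*)[\nu]$, and let
$\tau:\cF_k\to\Z$ be the coefficient of $[0]$. By Theorem \ref{thm:fact} this is a
commutative ring with unit $[0]$, and
\begin{equation}\label{eq:tqft}
r_g(\vl)=\tau\big(\Omega^g[\lambda_1]\cdots[\lambda_n]\big).
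\end{equation}
We extend $r_g$ multilinearly to $\cF_k$.

The subgroup $\cF_k^\circ$ is a subring. Indeed, for the trivial bundle on $\PP^1$,
the coinvariants are a quotient of the $\g$-coinvariants of the tensor product of
the three top components. These are simple $\g$-modules. If two are finite
dimensional and the coinvariants are nonzero, then the third is finite dimensional.

\section{Hecke modifications and the fusion ring}\label{sec:hecke}

In this section we determine the product of $\cF_k$. Write
$c_vc_w=\sum_um_{vw}^u\,c_u$ in $H_*(\Gr)$.

\begin{theorem}\label{thm:ring}
For $a_1,a_2\in\cF_k^\circ$ and $v,w\in\Wt/W$,
\[
(va_1)(wa_2)=\sum_{u\in\Wt/W}m_{vw}^u\;u(a_1a_2).
\]
\end{theorem}

We first replace ranks by Euler characteristics, and then compute these in $\Gr$.
For this section, $G$ is the \emph{adjoint} group and the curve is
$(\PP^1,p_1,p_2,p_3)$. The stack $\cP$ is then disconnected. The twisted
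$\cD$-modules $\cV_{\vl}$ are defined on all of it by the same localization, and on
the neutral component they have the same fibers as before. Let
\[
\cY=G[z^{-1}]\backslash G((z))/I
\]
be the stack of bundles with a flag at $p_3$ only. By the Birkhoff decomposition,
each point of $\cY$ is represented by an element of $\Wt$, and each quasi-compact
open substack has finitely many points. The element $1$ represents the open point of
the neutral component.

\subsection{Reduction to Euler characteristics}
For a constructible function $f$ on $\cP$, a marked point, and $w\in\Wt$, put
\[
(wf)(E)=\int f\,d\chi ,
\]
where the integral, with respect to Euler characteristic, is over the cell $IwI/I$ of
modifications of $E$ at that point in relative position $w$. These operators
multiply as in $\Wt$ when lengths add. Also $s_j+1$ is integration over the fibers of
a $\PP^1$-bundle, so $(s_j+1)^2=2(s_j+1)$ and $s_j^2=1$. We thus have an action of
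$\Wt^3$ (compare \cite{AM}).

If $\cV_{\vl}$ is regular holonomic, define the constructible function
\[
f_{\vl}(E)=\sum_i(-1)^i\dim\operatorname{Tor}_i^{\cO}(\C_E,\cV_{\vl}),
\]
computed on any smooth chart. At a very stable point of the neutral component its
value is $r_0(\vl)$.

\begin{proposition}\label{prop:equiv}
All the modules $\cV_{\vl}$, $\vl\in A_k^3$, are regular holonomic. The linear
extension of $\vl\mapsto f_{\vl}$ to $\cF_k^{\otimes3}$ is $\Wt^3$-equivariant. If
$\lambda_1$ and $\lambda_2$ are integral, then $f_{\vl}$ is pulled back from $\cY$.
\end{proposition}

\begin{proof}
Suppose first that $\lambda_1,\lambda_2$ are integral, so that $L(\lambda_1)$ and
$L(\lambda_2)$ are $\g[[z]]$-integrable. Work over a quasi-compact open part of
$\cY$. Pull $\cV_{\vl}$ back to the variety of bundles with deep level structures at
the three points, and then to the $\mathbb G_m$-torsor of the determinant. Since the
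twist is rational, we obtain a coherent $\cD$-module that is equivariant under a
finite cover of a finite dimensional quotient of
$G[[z]]^2\times I\times\mathbb G_m$. This group has finitely many orbits, indexed by
points of $\cY$. So the module is regular holonomic \cite[Thm.\ 11.6.1]{HTT}, and
$f_{\vl}$ comes from $\cY$.

Every triple is reached from an integral one by the moves \eqref{eq:action}. It
remains to show that each move preserves regular holonomicity and has the stated
effect on $f$. Fix a marked point with weight $\lambda$, and drop the other weights
from the notation.

\emph{Length zero.} Such an $\omega$ normalizes $I$, so it defines an automorphism of
$\cP$. Conjugation by $\omega$ takes $L(\lambda)$ to $L(\omega\cdot\lambda)$. Hence
$\cV_\lambda$ pulls back to $\cV_{\omega\cdot\lambda}$, and
$\omega f_\lambda=f_{\omega\cdot\lambda}$.

\emph{An integral simple root.} Let $P_j\supset I$ be the minimal parahoric subgroup
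of $\alpha_j\in\Delta(\lambda)$. Then $L(\lambda)$ is integrable for the
$\mathfrak{sl}_2$ of $\alpha_j$. So, locally and up to a line bundle, $\cV_\lambda$
is a pull-back along the fibration of $\cP$ with fiber $P_j/I=\PP^1$. Thus
$f_\lambda$ is constant on the fibers, and $s_jf_\lambda=f_\lambda$.

\emph{A nonintegral simple root.} Let $\mathfrak l$ be the Levi subalgebra of
$\alpha_j$ in $\gh$. Let $\cD_\lambda$ be the sheaf of twisted differential operators
on $\PP^1$ whose fibers are the Verma modules of $\mathfrak l$ of highest weight
$\lambda$. We use the following results of Beilinson and Bernstein \cite{BB1,BB2},
valid because $\langle\lambda+\rho,\alpha_j^\vee\rangle\notin\Z$. The algebras
$\Gamma(\cD_\lambda)$ and $\Gamma(\cD_{s_j\cdot\lambda})$ are the same quotient of
$U(\mathfrak l)$. For both sheaves, $\Gamma$ is an equivalence onto the modules over
this algebra. The resulting equivalence
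\[
\Phi:\cD_\lambda\text{-mod}\longrightarrow\cD_{s_j\cdot\lambda}\text{-mod}
\]
is the intertwining functor. That is, it is given by pulling back to the complement
of the diagonal in $\PP^1\times\PP^1$, twisting by a line bundle, and taking the
derived $\cD$-module direct image under the other projection.

Choose an affine chart $U$ of the base of the fibration that lifts to $\widehat\cP$.
Its preimage in $\cP$ is $U\times\PP^1$. The family over $\PP^1$ of conjugates of
$M(\lambda)$ is $\Ind\cD_\lambda$, where the induction is from the parahoric
subalgebra to $\gh$. So on $U\times\PP^1$ the module $\cV_\lambda$ is obtained from
$\cD_\lambda$ by four operations: induce; apply $M\mapsto\overline M$; tensor with
$\cO_U$ and the modules at the other points; take coinvariants. Each is built from
direct sums and cokernels of $\cD_\lambda$-linear maps, and the same description
gives the action of the differential operators on $U$. Now $\Phi$ takes $\cD_\lambda$
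to $\cD_{s_j\cdot\lambda}$ compatibly with $\mathfrak l$, and it commutes with direct
sums and cokernels. Hence
\[
\Phi(\cV_\lambda)=\cV_{s_j\cdot\lambda}\quad\text{on }U\times\PP^1 .
\]
Inverse and direct images preserve regular holonomicity. By base change, the derived
fiber of $\Phi(\cV_\lambda)$ at $E$ is the de Rham cohomology, shifted by one, of the
derived restriction of $\cV_\lambda$ to the affine line $\PP^1\setminus\{E\}$. For a
regular holonomic complex, the Euler characteristic of de Rham cohomology is the
integral of the local Euler characteristics. Therefore
$f_{s_j\cdot\lambda}=-s_jf_\lambda$, as \eqref{eq:action} requires.
\end{proof}

\subsection{Reduction to the affine Grassmannian}
Let $c_*$ be MacPherson's transformation from constructible functions to Borel--Moore
homology \cite{Mac}. It commutes with proper push-forward, and
$c_*(1_Z)=c(TZ)\cap[Z]$ for smooth $Z$. By definition $c_w=c_*(1_{X_w})$. On a smooth
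variety $Y$, put $s(f)=c(TY)^{-1}\cap c_*(f)\in H^*(Y)$.

We use Sch\"urmann's theorem \cite{Sch}. If a map $\phi:Z\to Y$ of smooth varieties is
transverse to a Whitney stratification adapted to $f$, then
$\phi^*s(f)=s(\phi^*f)$. For projective $Z$ this gives
\begin{equation}\label{eq:vrr}
\int_Z\phi^*f\,d\chi=\big\langle s(f),\,\phi_*c_*(1_Z)\big\rangle .
\end{equation}
It is applied to generic intersections of Schubert cells in \cite{SSW}. Here very
stability plays the role of genericity.

\begin{lemma}\label{lem:csm}
Let $f$ be a function on $\cY$, and let $E\in\cP$ be very stable with trivial
underlying bundle. There is a linear form $\ell_f$ on $H_*(\Gr)$ such that, for all
$v,w\in\Wt$,
\[
\big((v,w,1)f\big)(E)=\ell_f(c_vc_w).
\]
\end{lemma}

\begin{proof}
Let $Y$ parametrize bundles with a formal trivialization at $p_3$, so that
$\cY=Y/I$. Modifying $E$ at $p_1$ and $p_2$, in constant frames adapted to the two
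flags, defines $\phi:\Gr\times\Gr\to Y$. The map $IwI/I\to X_w$ has affine spaces as
fibers. So the left side is $\int_{X_v\times X_w}\phi^*f\,d\chi$.

Over a bounded set of bundles, $Y$ is a limit of smooth quasi-projective varieties,
given by finite level structures. The $I$-orbits form a Whitney stratification of each
of them. The classes $s(f)$ are compatible with smooth pull-back, so they define a
linear form on $H_*(Y)$. We compute on these finite approximations.

We claim that the restriction of $\phi$ to each $(I\times I)$-orbit is transverse to
the $I$-orbits of $Y$. Let $E'$ be a modification of $E$. A covector at $E'$ conormal
to the $I$-orbit is a Higgs field $\varphi$ on $E'$ with a pole only at $p_3$. It is
nilpotent, because $K_{\PP^1}(p_3)$ has negative degree. Regard $\varphi$ as a
meromorphic field on $E$. Its pairing with the tangent vector defined by
$X\in\operatorname{Lie}I$ at $p_i$ is $\pm\Res_{p_i}(\varphi,X)$. If all these
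pairings vanish for $i=1,2$, then $\varphi$ is a Higgs field on the parabolic bundle
$E$. Since $E$ is very stable, $\varphi=0$. This proves the claim.

Consequently \eqref{eq:vrr} applies to any product of two Bott--Samelson resolutions
of Schubert varieties, as these are $I$-equivariant. The push-forwards of the constant
functions on such resolutions are unitriangular in the $1_{X_w}$. By linearity,
\[
\int_{X_v\times X_w}\phi^*f\,d\chi=\big\langle s(f),\,\phi_*(c_v\times c_w)\big\rangle .
\]
Finally, move the frames to the standard one and let $p_2$ tend to $p_1$. Fusion of
modifications induces the Pontryagin product on homology (see \cite{YZ}). So
$\phi_*(c_v\times c_w)=\iota_*(c_vc_w)$, where $\iota=\phi(\,\cdot\,,1)$. Take
$\ell_f=\langle s(f),\iota_*(\,\cdot\,)\rangle$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:ring}}
Let $b\in\cF_k$ and $f=f_{a_1,a_2,b}$, a function on $\cY$. The maximal torus preserves
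the pull-back of $f$ to $G((z))/I$, and its only fixed point in $IuI/I$ is $u$. Hence
$f(u)=((1,1,u)f)(1)$ for $u\in\Wt$. By Proposition \ref{prop:equiv},
\[
f(u)=r_0(a_1,a_2,ub)=\tau\big(a_1a_2\cdot ub\big).
\]
This depends only on the product $a_1a_2$, so $f=f_{a_1a_2,[0],b}$ as well. We now
use Proposition \ref{prop:equiv} and Lemma \ref{lem:csm} once for each description of
$f$:
\[
r_0(va_1,wa_2,b)=\ell_f(c_vc_w)=\sum_um_{vw}^u\,\ell_f(c_u)
=\sum_um_{vw}^u\;r_0\big(u(a_1a_2),[0],b\big).
\]
The pairing $\tau(ab)$ is nondegenerate, and the theorem follows. \qed

\section{The Verlinde formula at fractional level}\label{sec:proof}

\begin{proof}[Proof of the Main Theorem]
Parts (1) and (2) are Proposition \ref{prop:conn}. For (3), the basis $A_k$ is
orthonormal for the form $\tau(ab^*)$. The involution $*$ comes from a diagram
automorphism, so it is a ring automorphism, and multiplication by $a^*$ is adjoint to
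multiplication by $a$. The multiplication operators are therefore normal, and $\cF_k$
is reduced. The trace of multiplication by $a$ is $\tau(\Omega a)$. Since
$\xi(\Omega)=\sum_\mu|\xi([\mu])|^2>0$, we get $\tau(a)=\sum_\xi\xi(a)/\xi(\Omega)$.
Now apply \eqref{eq:tqft}. The map in (4) is multiplicative by Theorem \ref{thm:ring},
and it is onto because $A_k\subset\Wt\cdot A_k^\circ$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:product}]
The hypothesis makes $q$ prime to $r^\vee$. So $\Delta(0)=\{\alpha+jq\delta\}$ and
$W(0)=qQ^\vee\rtimes W$. It also gives $\Lambda^\vee=Q^\vee+q\Lambda^\vee$ and
$Q^\vee\cap q\Lambda=qQ^\vee$. Translations by $q\Lambda^\vee$ preserve integral
weights. Hence the elements $t_\nu[\mu]$, for $\mu\in A_k^\circ$ and
$\nu\in Q^\vee/qQ^\vee$, form the basis of $\cF_k$ up to signs.

Let $\Gr^0$ be the neutral component. By part (4),
\[
\cF_k=\cF_k^\circ\otimes\mathcal R_q,\qquad
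\mathcal R_q=H_*(\Gr^0)\big/\operatorname{span}\{c_{t_\nu}-c_{t_{\nu+q\eta}}:\nu,\eta\in Q^\vee\}.
\]
The form $\tau$ is the product of its restrictions to the two factors. On
$\mathcal R_q$ it sends $c_{t_\nu}$ to $1$ if $\nu\in qQ^\vee$, and to $0$ otherwise.
So the pair $(\mathcal R_q,\tau)$ does not depend on $p$. The element $\Omega$ is the
sum of the products of dual bases, so it factors as $\Omega^\circ\otimes\Omega_q$. The
formula follows from \eqref{eq:tqft}, with $N_g(q)=\tau(\Omega_q^g)$. The structure
constants in the basis $A_k$ are nonnegative, so
$N_g(q)\ge\tau(\Omega_q)^g=q^{g\rk G}$. The last assertion is Proposition
\ref{prop:KW}.
\end{proof}

\begin{remark}
The condition $\lambda_i\in A_k$ is automatic for most powers of a polarization. Let
$\cL_{l,\vl}$ be a line bundle with $l>0$ and weights in the alcove of level $l$. Let
$a=b/q>0$, with $q$ prime to $blr^\vee$, and put $k=al$. The weights $a\lambda_i$ lie
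in the alcove of level $k$. We can solve $p\nu_i\equiv b\lambda_i$ modulo $q\Lambda$
with $\nu_i\in\Lambda^\vee$, and then $t_{-\nu_i}\cdot a\lambda_i$ is integral. So
$a\lambda_i\in A_k$.
\end{remark}

\begin{example}\label{ex:sl3}
Let $G=\mathsf{SL}_3$ and $q=2$. To compute $N_g(2)$ take $p=3$, so that
$\cF_k^\circ=\Z$. The basis of $\cF_k$ is $1$, $e_1$, $e_2$, $x$, where
$e_i=[-\frac32\omega_i]$ and $x=[-\frac12\rho]$. The $e_i$ are the images of the point
classes of the two other components of $\Gr$. So $\{1,e_1,e_2\}$ is a cyclic group,
which must fix $x$.

The closure of $X_{s_0}$ is a line, with class $\sigma$. The closures of $X_{s_1s_0}$
and $X_{s_2s_0}$ are projective planes, with classes $\sigma_1,\sigma_2$, and
$\sigma^2=\sigma_1+\sigma_2$. From $c_{s_0}=\sigma+1$ and
$c_{s_is_0}=\sigma_i+2\sigma+1$ we obtain
\[
c_{s_0}^2=c_{s_1s_0}+c_{s_2s_0}-2c_{s_0}+1 .
\]
By \eqref{eq:action}, $c_{s_0}$ maps to $-x$ and $c_{s_is_0}$ maps to $e_i$. Hence
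$x^2=1+e_1+e_2+2x$ (compare \cite{FGP}). This is the character ring of the alternating
group on four letters. The values $\xi(\Omega)$ are the orders of its centralizers, so
\[
N_g(2)=12^{g-1}+4^{g-1}+2\cdot3^{g-1}.
\]
The level $k=\frac12$ has $p=7$, which gives the count stated in the introduction.
\end{example}

\appendix
\section{Fusion of integral weights}

Let $n_{\lambda\mu}^\eta$ be the multiplicity of $V_\eta$ in $V_\lambda\otimes V_\mu$,
for finite dimensional simple $\g$-modules. For integral $\eta$, put $[\eta]=0$ if
$\eta$ is fixed by a reflection of $W(0)$.

\begin{proposition}\label{prop:KW}
Assume $G\ne F_4$, and $3\nmid q$ if $G=G_2$. Then
$[\lambda][\mu]=\sum_\eta n_{\lambda\mu}^\eta[\eta]$ for $\lambda,\mu\in A_k^\circ$.
In particular, if $q$ is prime to $r^\vee$, then $\cF_k^\circ$ is the Verlinde ring of
level $p-h^\vee$.
\end{proposition}

\begin{proof}
For simply laced $G$ this is Creutzig's computation of the fusion rules of ordinary
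modules \cite{Cr}. In the other cases we reduce to fundamental weights, as Faltings
does at integral level \cite{Fa}.

Let $\vartheta$ be the highest root if $q$ is prime to $r^\vee$, and the highest short
root otherwise. Put $|\eta|=\langle\eta,\vartheta^\vee\rangle$. Then $W(0)$ is
generated by $W$ and the reflection $s$ in the wall $|\eta+\rho|=p$. The set
$A_k^\circ$ consists of the dominant integral weights with $|\eta|\le l$, where
$l=p-|\rho|-1$. We may assume $l\ge1$. Let $N_\lambda$ and $K_\lambda$ be the operators
on $\cF_k^\circ$ given by the two sides of the formula. By Brauer's rule,
$V_\lambda\mapsto K_\lambda$ is a ring homomorphism.

The kernel of $\Ind V_\nu\to L(\nu)$ is a quotient of $\Ind V_{s\cdot\nu}$ \cite{KW}.
By Lemma \ref{lem:add}(2), we may use induced modules at the other two points of
$\PP^1$. For three induced modules, the coinvariants are the $\g$-coinvariants of the
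top components. Hence
\begin{equation}\label{eq:ineq}
n_{\lambda\mu}^\nu\ \ge\ r_0(\lambda,\mu,\nu^*)\ \ge\
n_{\lambda\mu}^\nu-n_{\lambda\mu}^{s\cdot\nu}.
\end{equation}
Since $|s\cdot\nu|\ge l+2$, the formula holds when $|\lambda|+|\mu|\le l+1$. By
induction on the dominance order, it remains to treat fundamental $\lambda$.

In our cases, fundamental weights have $|\lambda|\le2$, and we have just settled
$|\lambda|=1$. If $|\lambda|=2$ occurs, then $\vartheta$ is a fundamental weight. So for
dominant $\eta$ with $|\eta|=l+2$, the weight $s\cdot\eta=\eta-\vartheta$ is dominant or
singular. The right side of \eqref{eq:ineq} is then the entry of $K_\lambda$, and
$N_\lambda\ge K_\lambda$ entrywise.

Let $d(\mu)$ be the character of $V_\mu$ at $\exp(2\pi i\rho/p)$ if $\vartheta$ is long,
and at $\exp(2\pi i\rho^\vee/p)$ if it is short. By Weyl's formula, $d$ is positive on
$A_k^\circ$ and $d\circ K_\lambda=d(\lambda)d$. Let $\lambda_0$ be the highest weight of
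the spin, standard or seven dimensional representation, in types $B$, $C$, $G_2$
respectively. Then $|\lambda_0|=1$, so $N_{\lambda_0}=K_{\lambda_0}$. This nonnegative
matrix is irreducible: any weight can be brought to $0$ within $A_k^\circ$ by adding
extremal weights of $V_{\lambda_0}$. By the Perron--Frobenius theorem, $d$ spans one of
its eigenspaces. Since $N_\lambda$ commutes with it and $N_\lambda[0]=[\lambda]$, we get
$d\circ N_\lambda=d(\lambda)d$. So the nonnegative matrix $N_\lambda-K_\lambda$ is killed
by a positive vector, and it is zero.
\end{proof}

\end{document}
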